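# Universality and dense smooth phases in the quasi-periodic dimer model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider dimers on the honeycomb lattice with weak analytic quasi-periodic weights, modulated in both directions with any number of Diophantine frequencies. We prove that for almost every slope there is a unique covariant Gibbs state, and that its height function converges to the Gaussian free field with the same stiffness as in the periodic model. The smallness threshold does not depend on the slope. Exceptional slopes cannot be avoided: for generic weights, every slope that resonates with the frequencies gives a smooth phase. The proof is a multiscale analysis near the Fermi points which goes through their resonances, with the magnetic field as a counterterm.

## 1. Introduction

### 1.1. Height fluctuations and disorder

A perfect matching of a planar bipartite graph defines a discrete surface. For periodic weights, these random surfaces were classified by Kenyon, Okounkov and Sheffield [KOS]. Each non-extremal slope carries a unique ergodic Gibbs measure [S]. Finitely many slopes are smooth, with bounded height fluctuations. All the others are rough, with height variance $\pi^{-2}\log|x-y|$ to leading order, whatever the weights. The scaling limit in the rough phase is the Gaussian free field; see [K1, K2] for the square and honeycomb lattices.

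It is natural to ask what survives without periodicity, when there is no spectral curve to compute with. For independent random weights the free field is predicted to be unstable, with variance of order $\log^2|x-y|$ [CO, TD]. For quasi-periodic weights perturbation theory meets small divisors, and these depend on the slope. We solve the problem for weak quasi-periodic weights and almost every slope.

### 1.2. Main result

The model is defined as follows.

1. The honeycomb lattice has white and black vertices $\mathrm w_x,\mathrm b_x$, $x\in\mathbb Z^2$. The edge of type $j\in\{0,1,2\}$ at $x$ joins $\mathrm w_x$ to $\mathrm b_{x+e_j}$, where $e_0=0$ and $e_1,e_2$ is the standard basis.

2. This edge has weight $\exp\phi_j(\theta+\Omega x)$. Here $\theta\in\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, $\Omega$ is a real $d\times2$ matrix, and the $\phi_j$ are real functions with
$$\|\phi\|:=\sum_{j,n}|\hat\phi_{j,n}|e^{s_0|n|}<\infty,\qquad s_0>0 .$$

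3. The momenta $\omega_n=\Omega^{T}n\in\mathbb T^2$ satisfy, for some $\gamma>0$ and $\tau\ge d$,
$$|\omega_n\cdot e|\ge\gamma|n|^{-\tau},\qquad n\in\mathbb Z^d\setminus\{0\},\quad e\in\{e_1,e_2,e_1-e_2\}.\tag{1.1}$$
On a torus, $|\cdot|$ is the distance from $0$. Almost every $\Omega$ satisfies (1.1) for some $\gamma,\tau$.

A *slope* is a triple $\rho=(\rho_0,\rho_1,\rho_2)$ of positive numbers with sum one. A *state* is a measurable family $(\nu_\theta)$ of Gibbs measures on perfect matchings such that $d\theta\,\nu_\theta(d\xi)$ is translation invariant. Here $d\theta$ is normalized, and translations act on the phase by $\theta\mapsto\theta+\Omega x$. The state has slope $\rho$ if, almost surely, dimers of type $j$ have density $\rho_j$. We identify states that agree for almost every $\theta$.

The centered height $h$ is defined on the faces, which we label by $\mathbb Z^2$, up to an additive constant. It increases by $\mathbf 1_{e\in\xi}-\nu_\theta(e\in\xi)$ when $e$ is crossed with its black end on the left.

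Put
$$p=p(\rho)=(\pi-\pi\rho_2,\ \pi+\pi\rho_1)\in\mathbb T^2 .$$
We call $\rho$ *resonant* if $2p=\omega_n$ for some $n$. We call it *Diophantine* if, for some $\kappa>0$,
$$|2p-\omega_n|\ge\kappa(1+|n|)^{-\tau}\qquad\text{for all } n\in\mathbb Z^d.\tag{1.2}$$
By the Borel–Cantelli lemma, almost every slope is Diophantine.

**Theorem 1.1.** *Assume 1–3. There is $\lambda_0=\lambda_0(s_0,\gamma,\tau,d)>0$ such that the following holds for $\|\phi\|<\lambda_0$.*

1. *For every Diophantine $\rho$ there is exactly one state $(\mu_\theta)$ of slope $\rho$. It has a version which is determinantal and weakly continuous in $\theta$.*

2. *For such $\rho$ there is a real-linear isomorphism $\zeta:\mathbb R^2\to\mathbb C$ with the following property. For every $\theta$ and every $u\in C_c^\infty(\mathbb R^2;\mathbb R)$ with $\int u=0$, the variable $\int u(z)h(\lfloor z/\varepsilon\rfloor)dz$ converges under $\mu_\theta$ as $\varepsilon\to0$, in law and in moments, to a centered Gaussian of variance*
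$$-\frac1{2\pi^2}\iint u(z)u(z')\log|\zeta(z-z')|\,dz\,dz'.\tag{1.3}$$

3. *For $\phi$ in a residual subset of the ball $\|\phi\|<\lambda_0$, every resonant slope carries exactly one state. Its dimer correlations decay exponentially, and $\sup_{x,y}\operatorname{Var}(h(x)-h(y))<\infty$.*

**Remark 1.2.**

1. The disorder changes the conformal structure $\zeta$ and modulates the amplitude of the dimer correlations, see (5.1). It does not change the constant in (1.3).
2. The threshold $\lambda_0$ is independent of $\kappa$ and of the distance of $\rho$ from the frozen slopes. This is what allows almost every slope at fixed weights.
3. If $\Omega x\notin2\pi\mathbb Z^d$ for all $x\in\mathbb Z^2\setminus\{0\}$, the resonant slopes are dense. Generically, rough and smooth slopes are then both dense.
4. If $\lambda_0$ may depend on a lower bound for $\min_j\rho_j$, the proof needs only $|\omega_n|\ge\gamma|n|^{-\tau}$ in place of (1.1). This covers diagonal $\Omega$.
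5. We make no claim about the remaining null set of slopes, or about large $\phi$.

### 1.3. Sketch of the proof

At $\phi=0$ the symbol of the Kasteleyn operator $K$ vanishes at two Fermi points $\pm p$. The harmonic $n$ of the disorder transfers momentum $\omega_n$.

We start from the mechanism that Gallone and Mastropietro [GM] used for the quasi-periodic Ising model. By the Diophantine condition, a non-zero harmonic that connects two momenta near one Fermi point has very large $|n|$, and so is negligible. The zero harmonic is absorbed into the propagator, and a counterterm keeps the singularity in place. Section 3 turns this into a statement about conjugating $K$.

For dimers a harmonic can also connect the two Fermi points. Since $\kappa$ in (1.2) is arbitrary, $|2p-\omega_n|$ may be much smaller than the amplitude of that harmonic. In Section 4 we keep such a harmonic in the propagator, which becomes a massive $2\times2$ Dirac symbol. We tune the magnetic field so that its determinant vanishes at the prescribed momenta, and then return to a scalar symbol. After finitely many such events, the iteration converges to a factorization $LKR=P$ with $P$ translation invariant.

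In Section 5, differentiating this factorization gives a Ward identity which fixes the constant in (1.3). Section 6 treats exact resonances. Appendix A identifies the Gibbs state, and Appendix B deals with nearly frozen slopes.

### 1.4. Comparison with previous results

Several non-periodic dimer models are exactly solvable. These include isoradial weights [dT] and Fock's weights [BCT], which come from a curve of finite genus. The convergence theorems of [BLR, CLR] need no periodicity, but they take as input an invariance principle or a suitable embedding of the graph. Random weights that are constant in one direction are studied in [MT]. Universality for non-integrable dimers [GMT, GMRT] and free field convergence for the six-vertex model [DKLM] concern translation-invariant or periodic interactions. To our knowledge, for general quasi-periodic weights, free field fluctuations were not known even on a set of slopes of positive measure.

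The Ising model of [GM] has a single Fermi point, so that no condition like (1.2) arises. For Weyl semimetals, which have two, resonances are excluded by restricting the parameters [M]. Applied to dimers, that restriction would make $\lambda_0$ depend on $\kappa$.

The strategy of going through resonances is Eliasson's [E], and that of opening a collapsed gap by a small perturbation is due to Moser and Pöschel [MP]. Both concern one-dimensional Schrödinger operators and rely on transfer matrices, which are not available here. Defining the iteration for all parameters and checking non-resonance afterwards is a standard KAM device. The moment method in Section 5 is Kenyon's [K1], with separated paths as in [GMT].

## 2. Determinantal representation

For a magnetic field $B=(B_1,B_2)\in\mathbb R^2$, with $B_0=0$, define
$$K=K^{(0)}+K^{(1)}+K^{(2)},\qquad (K^{(j)}\psi)(x)=e^{B_j+\phi_j(\theta+\Omega x)}\psi(x+e_j).$$
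Rows correspond to white vertices and columns to black ones. The field is a gauge factor, so it does not affect the Gibbs property.

We use $\theta$-dependent operators on $\ell^2(\mathbb Z^2)$ of the form
$$Xe^{ik\cdot x}=\sum_nX_n(k)\,e^{in\cdot\theta}e^{i(k+\omega_n)\cdot x},\qquad \|X\|_s=\sum_n\|X_n\|_{C^{10}}\,e^{s|n|}.$$
The product is $(XY)_n(k)=\sum_mX_{n-m}(k+\omega_m)Y_m(k)$. We normalize the $C^{10}$ norm so that $\|\cdot\|_s$ is submultiplicative. If $X$ depends on $B$ in a disc, the $C^{10}$ norm is taken in $(k,B)$. We call $X$ *scalar* if $X_n=0$ for $n\ne0$, and *real* if $X_{-n}(-k)=\overline{X_n(k)}$.

The functional
$$\langle X\rangle=\int X_\theta(0,0)\,d\theta=\frac1{4\pi^2}\int X_0(k)\,dk$$
is a trace on the bounded covariant operators. We write $L^1$ for their completion in the norm $\langle|X|\rangle$. The map $\partial_j=\partial/\partial k_j$ is a derivation with $\langle\partial_jX\rangle=0$, and $\partial_jK=iK^{(j)}$. When $X^{-1}\in L^1$, set
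$$w(X)=\big(-i\langle X^{-1}\partial_jX\rangle\big)_{j=1,2}.$$
We use three properties of $w$.

- If $L,R$ are invertible, then $w(LXR)=w(L)+w(X)+w(R)$.
- Along a smooth path of invertible operators, the derivative of $w_j$ is $-i\langle\partial_j(X^{-1}\dot X)\rangle=0$. In particular $w(X)=0$ if $\|X-1\|_0<1$.
- For scalars, $w(P')=w(P)$ if $P'/P$ has a logarithm in $W^{1,1}(\mathbb T^2)$.

At $\phi=0$, $K$ is the scalar
$$P^0(k,B)=1+e^{B_1+ik_1}+e^{B_2+ik_2}.$$
Let $e^{B^0_j}=\sin\pi\rho_j/\sin\pi\rho_0$. Then $P^0(\cdot,B^0)$ has exactly two zeros $\pm p$, and both are non-degenerate. The residue theorem gives $w(P^0(\cdot,B^0))=(\rho_1,\rho_2)$.

**Lemma 2.1.** *Suppose that for some $B$ the operator $K$ has an inverse in $L^1$. Suppose that its entries are bounded, continuous in $\theta$, and tend uniformly to zero away from the diagonal. If $w(K)=(\rho_1,\rho_2)$ for a slope $\rho$, then there is exactly one state of slope $\rho$. For distinct edges $\mathrm w_i\mathrm b_i$ it is given by*
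$$\mu_\theta(\mathrm w_1\mathrm b_1,\dots,\mathrm w_m\mathrm b_m\in\xi)=\det\big[K(\mathrm w_i,\mathrm b_i)K^{-1}(\mathrm b_i,\mathrm w_j)\big]_{i,j\le m}.\tag{2.1}$$

The proof is in Appendix A. The next two sections establish the following factorization.

**Lemma 2.2.** *Let $\|\phi\|<\lambda_0$ and let $\rho$ be Diophantine. There are a field $B$, real invertible operators $L,R$, and a real scalar $P\in C^{10}$ such that*
$$LKR=P,\qquad P(\pm p)=0,\qquad |P(k)|\ge c\operatorname{dist}(k,\pm p)\tag{2.2}$$
*for some $c>0$. Moreover $w(L)=w(R)=0$, $w(P)=(\rho_1,\rho_2)$, and*
$$\sum_n(1+|n|)\big(\|L_n\|_{C^{10}}+\|R_n\|_{C^{10}}\big)<\infty .$$

The lattice symmetries fixing $\mathrm w_0$ permute the edge types, and permute the three directions in (1.1) up to sign. We may therefore assume $\rho_0\ge\rho_1\ge\rho_2$ whenever a slope is fixed.

## 3. Integration of the non-resonant harmonics

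### 3.1. Normal forms

A *normal form of type I* is a real scalar $N$. Its only resonant harmonic is $n=0$, and we set $\Delta_N=N$.

For *type II*, fix $n_*\ne0$, a point $k_0$ with $k_0+\omega_{n_*}=-k_0$, and a radius $r_0$ with
$$2r_0<\min(|\omega_{n_*}|,|\omega_{2n_*}|).\tag{3.1}$$
The resonant harmonics are $0$ and $\pm n_*$. The *inner discs* are the discs of radius $r_0/2$ about $\pm k_0$. A normal form is a real operator $N$ with only resonant harmonics, such that $N_{\pm n_*}$ is supported in the inner disc about $\pm k_0$.

For $|q|\le r_0$, such an $N$ acts on the pair of momenta $(k_0+q,-k_0+q)$ by the matrix
$$M(q)=\begin{pmatrix}N_0(k_0+q)&N_{-n_*}(-k_0+q)\\N_{n_*}(k_0+q)&N_0(-k_0+q)\end{pmatrix}.\tag{3.2}$$
On all other momenta it acts by the scalar $N_0$. Reality gives $M_{22}(q)=\overline{M_{11}(-q)}$ and $M_{21}(q)=\overline{M_{12}(-q)}$. We define $\Delta_N$ only on the two discs of radius $r_0$, by $\Delta_N(\pm k_0+q)=\det M(q)$.

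### 3.2. The iteration

**Lemma 3.1.** *There are absolute constants $\sigma\in(0,1/20)$ and $Q_0$ with the following property. Let $Q\ge Q_0$. Let $N$ be a normal form and $V$ a real operator, both depending on $B$ in a disc, with*
$$\|N\|_s\le Q,\qquad \|V\|_s\le\varepsilon\le Q^{-3/\sigma}.$$
*In type II assume also that $s|n_*|\le1$, and that $|N_0|\ge1/Q$ outside the inner discs. Put*
$$\varepsilon_j=\varepsilon^{(3/2)^j},\qquad H_j=s^{-1}\log^3(1/\varepsilon_j).$$
*Then there are a normal form $N^\infty$ of the same type and, for $0\le J\le\infty$, real operators $L^J,R^J,W^J$, all defined on the whole disc, such that in the norm $\|\cdot\|_{s/2}$*
$$\|N^\infty-N\|\le\varepsilon^{-1/2}\|V\|_s,\qquad \|L^J-1\|,\ \|R^J-1\|\le\varepsilon^{1/2},\qquad \|W^J\|\le\varepsilon_J^{1/2}.$$
*Let $Z_j(B)=\{k:|\Delta_{N^\infty}(k,B)|\le2\varepsilon_j^\sigma\}$. The identity*
$$L^J(N+V)R^J=N^\infty+W^J$$
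*holds at every $B$ for which*
$$\omega_n\notin Z_j(B)-Z_j(B)\quad\text{for all } j<J \text{ and all non-resonant } n \text{ with } |n|\le H_j.\tag{3.3}$$

*Proof.* Let $s_j=s(1+2^{-j})/2$. Starting from $N,V$, we construct $N^j,V^j$ with $\|V^j\|_{s_j}\le\varepsilon_j$.

Fix a smooth function $\chi_0$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Set
$$\chi=\chi_0\big(\varepsilon_j^{-2\sigma}|\Delta_{N^j}|^2\big),\qquad G=(1-\chi)(N^j)^{-1}.$$
In type II we have $|\Delta_{N^j}|\ge(2Q)^{-2}>\varepsilon_j^\sigma$ for $r_0/2\le|q|\le r_0$. Hence $\chi$ is supported in the inner discs, and we extend it by zero. It is a multiple of the identity on each block (3.2). In both types, therefore, $GN^j=N^jG=1-\chi$.

By the chain rule and Cramer's rule, $\chi$ and $G$ have norm at most $(Q\varepsilon_j^{-\sigma})^{C_*}$, where $C_*>1$ is absolute. With $\sigma=1/(20C_*)$ this is at most $\varepsilon_j^{-1/10}$. Expanding the product gives
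$$(1-\chi V^jG)(N^j+V^j)(1-GV^j)=N^j+\chi V^j\chi+E,\tag{3.4}$$
$$\|E\|_{s_j}\le CQ\varepsilon_j^{-3/10}\|V^j\|_{s_j}^2 .$$

The harmonic $n$ of $\chi V^j\chi$ is $\chi(k+\omega_n)V^j_n(k)\chi(k)$. We divide the harmonics into three groups.

- The resonant ones are added to $N^j$ to form $N^{j+1}$. By (3.1) this is again a normal form, and $\|N^{j+1}-N^j\|_{s_j}\le\varepsilon_j^{-1/5}\|V^j\|_{s_j}$.
- The non-resonant ones with $|n|>H_j$ are added to $E$ to form $V^{j+1}$. In the norm $\|\cdot\|_{s_{j+1}}$ they gain a factor $e^{-(s_j-s_{j+1})H_j}\le\varepsilon_j$.
- The remaining ones are discarded.

It follows that $\|V^{j+1}\|_{s_{j+1}}\le\varepsilon_j^{1/2}\|V^j\|_{s_j}$, which closes the induction. Let $N^\infty=\lim N^j$ and $W^J=V^J+N^J-N^\infty$. Let $L^J,R^J$ be the products of the first $J$ left and right factors in (3.4). Summing over $j$ gives the stated bounds.

Finally, $|\Delta_{N^j}-\Delta_{N^\infty}|\le\varepsilon_j^\sigma$, so $\chi(\cdot,B)$ is supported in $Z_j(B)$. Under (3.3), every term discarded before step $J$ vanishes at $B$. ∎

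## 4. Resonances and the choice of the counterterm

### 4.1. The inductive hypothesis

In this section, exponents denoted by $C$ depend only on $\tau$. We fix $D$ large in terms of them, then $C_0$ large in terms of $D$. Last we fix $A_0$, large enough to absorb all multiplicative constants.

**Definition 4.1.** Let $A\ge A_0$. We say that $K$ is *reduced at scale $A$ with center $B_*$* if $|2p|\ge1/A$ and
$$LKR=P+V\qquad\text{for }|B-B_*|\le1/A .$$
Here $L,R$ are real and invertible in the algebra with norm $\|\cdot\|_{1/A}$, $w(L)=w(R)=0$, and $P$ is a real scalar. We require:

- (a) $\|P\|_{C^{10}}\le A$ and $\|V\|_{1/A}\le A^{-C_0}$;
- (b) $P(\pm p,B_*)=0$ and $|P(k,B_*)|\ge A^{-1}\operatorname{dist}(k,\pm p)$;
- (c) the map $\partial_BP(p,B_*):\mathbb R^2\to\mathbb C$ has an inverse of norm at most $A$;
- (d) $w(P(\cdot,B_*))=(\rho_1,\rho_2)$.

If $\rho_2$ exceeds a fixed positive constant and $\lambda_0$ is small, this holds at a fixed scale with $P=P^0$ and $B_*=B^0$. Appendix B provides an initial scale for all smaller $\rho_2$, with $\lambda_0$ independent of $\rho$.

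We call the scale $A$ *resonant* if $|2p-\omega_n|<A^{-D}$ for some $|n|\le A^2$. We show in each case how to pass to a scale $A'\ge A^2$, with a smaller disc of fields. Throughout, $\varepsilon=A^{-C_0}$.

### 4.2. Non-resonant scales

Put $A'=A^{2D}$. Apply Lemma 3.1 in type I with $Q=A$ and $s=1/A$. Let $J$ be the first index with $\varepsilon_J^{1/2}\le(A')^{-C_0}$. It is bounded in terms of $D$, so $H_j\le A^2$ for $j<J$.

Set $P'=N^\infty$. By (c) and the inverse function theorem, there is $B'$ with
$$P'(p,B')=0,\qquad|B'-B_*|\le2A\varepsilon^{1/2}.$$
The difference $P'(\cdot,B')-P(\cdot,B_*)$ vanishes at $\pm p$ and has $C^1$ norm at most $A^3\varepsilon^{1/2}$. Thus (b) and (c) hold with $2A$ in place of $A$. The ratio of the two symbols is within $1/2$ of $1$, which gives (d).

For $|B-B'|\le1/A'$, the sets $Z_j(B)$ lie within $A^{-D}/4$ of $\pm p$. For $0<|n|\le A^2$, the point $\omega_n$ is at distance at least $A^{-D}$ from $\{0,\pm2p\}$. Hence (3.3) holds, and $K$ is reduced at scale $A'$ with center $B'$.

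### 4.3. The massive block

**Lemma 4.2.** *Let $f,m$ be $C^3$ functions of $(z,\beta)\in\mathbb C^2$, $|z|,|\beta|\le1$, with $C^3$ norms at most $\eta$ and with $f(0,\beta)=0$. Put*
$$x=\beta+z+f,\qquad \Delta(z)=x(z)\overline{x(-z)}-m(z)\overline{m(-z)}.$$
*If $\eta$ is below an absolute constant and $0<t\le\eta$, there is $\beta_*=O(t+\sup|m|)$ such that, at $\beta=\beta_*$,*
$$\Delta(\pm t)=0,\qquad|\Delta(z)|\ge c(t+|z|)\operatorname{dist}(z,\pm t),\qquad|x(t)|\ge t.$$
*The zero at $-t$ has index $+1$, and $\partial_\beta\Delta(-t)$ has an inverse of norm $O(1/t)$.*

*Proof.* Subscripts $e,o$ denote the even and odd parts in $z$. Then $\Delta=X+iY$, where
$$X=|x_e|^2-|x_o|^2-|m_e|^2+|m_o|^2,\qquad Y=2\operatorname{Im}(x_o\bar x_e-m_o\bar m_e).\tag{4.1}$$
The function $X$ is even and $Y$ is odd. We have
$$x_e=\beta+O(\eta|z|^2),\qquad x_o=z+O(\eta|z|),\qquad m_o=O(\eta|z|),$$
and the same bounds hold for the $\beta$-derivatives of these remainders.

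At $z=t$ write $x_e=v\,x_o/|x_o|$. Then $X=Y=0$ provided that
$$\operatorname{Im}v=-\frac{\operatorname{Im}(m_o\bar m_e)}{|x_o|},\qquad \operatorname{Re}v=\big(|x_o|^2+|m_e|^2-|m_o|^2-(\operatorname{Im}v)^2\big)^{1/2}.$$
Regard these formulas as defining $v(\beta)$. The radicand is $(1+O(\eta))(t^2+|m_e|^2)$, so $\partial_\beta v=O(\eta)$. Therefore $\beta\mapsto v\,x_o/|x_o|-f_e$ is a contraction of the unit disc. Its fixed point satisfies
$$\beta_*=b(1+O(\eta)),\qquad b=(t^2+|m_e(t)|^2)^{1/2}\ge t .$$
In particular $|x(t)|\ge t$.

At $\beta_*$, differentiating (4.1) in $z$ gives
$$\nabla X=-2z+O(\eta|z|)\quad(|z|\le1),\qquad \nabla Y=(0,2b)+O(\eta b)\quad(|z|\le2t).$$
Since $X(t)=0$, we get $|X|\ge c(t+|z|)^2$ outside the annulus $\big||z|-t\big|\le t/10$. Inside the annulus, $|Y|\ge cbt$ unless $|\operatorname{Im}z|\le t/10$. The remaining points lie within $t/4$ of $\pm t$. On the disc $|z+t|\le t/4$, the differential of $(X/2t,Y/2b)$ is within $1/3$ of the identity. This gives the lower bound and the index.

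Finally, at $z=-t$ the $\beta$-differential of $(X/2b,Y/2t)$ is the identity plus $O(\eta)$. ∎

### 4.4. Resonant scales

Suppose that $|n_*|\le A^2$ and $0<\delta:=|2p-\omega_{n_*}|<A^{-D}$. Then $n_*\neq0$. Choose $k_0$ with $k_0+\omega_{n_*}=-k_0$ so that $q_*=-p-k_0$ has length $\delta/2$.

Put $r_0=A^{-3\tau-10}$, so that (3.1) holds. Restrict to $|B-B_*|\le r_0A^{-3}$. There $|P|\ge r_0/(4A)$ outside the inner discs. Apply Lemma 3.1 in type II with $Q=A^2/r_0$ and $s=A^{-2}$, and let $M$ be the block of $N^\infty$.

*Choice of the field.* Let $\alpha=\partial_kP(-p,B_*):\mathbb R^2\to\mathbb C$. By (a) and (b), both $\alpha$ and its inverse have norm $O(A)$. Take $a\in\mathbb C$ with $|a|=A^6/r_0$, and introduce
$$z=a\,\alpha(q),\qquad\beta=aM_{11}(0,B),\qquad x=aM_{11},\qquad m=aM_{12}.\tag{4.2}$$
We choose the argument of $a$ so that $q_*$ corresponds to $z=-t$ with $t>0$.

By (c), $\beta$ is a coordinate on a set of fields that covers $|\beta|\le1$. Taylor's formula shows that Lemma 4.2 applies with $\eta=1/A$, and that its $\Delta$ is $|a|^2\det M$. It gives a field $B'$ with $|B'-B_*|\le A^C(\delta+\varepsilon^{1/2})$ at which
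$$\det M(\pm q_*)=0,\qquad|\det M(q)|\ge A^{-C}(\delta+|q|)\operatorname{dist}(q,\pm q_*)\quad(|q|\le r_0).\tag{4.3}$$
For $|z|\ge1$ this bound follows directly from (b), because the off-diagonal entries are $O(\varepsilon^{1/2})$. We also have $|M_{22}(q_*)|\ge A^{-C}\delta$.

*Return to a scalar symbol.* Restrict to $|B-B'|\le\delta^6$. Take two smooth cutoffs:

- $\psi=1$ for $|q-q_*|\le\delta^2$, and $\psi=0$ for $|q-q_*|\ge2\delta^2$;
- $\psi_1=0$ for $|q|\le r_0/4$, and $\psi_1=1$ for $|q|\ge r_0/2$.

For $|q-q_*|\le\delta^2$ set $P_1=\det M/M_{22}$. On the rest of the disc $|q|\le r_0$ set
$$P_1=\alpha(q-q_*)\exp\Big(\psi\log\frac{\det M}{M_{22}\,\alpha(q-q_*)}+\psi_1\log\frac{M_{11}}{\alpha(q-q_*)}\Big).$$
The first logarithm exists on the annulus where it is used, by the index statement of Lemma 4.2. The second is the principal logarithm of a number close to $1$. Define $P_2(q)=\overline{P_1(-q)}$ and
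$$R'=\begin{pmatrix}1&-\psi(-q)M_{12}/M_{11}\\-\psi(q)M_{21}/M_{22}&1\end{pmatrix},\qquad L'=\begin{pmatrix}P_1&0\\0&P_2\end{pmatrix}(MR')^{-1}.$$
The two cutoffs in $R'$ have disjoint supports, so $\det R'=1$. Near $q_*$ the singularity of $L'$ is removable, since there
$$L'=\begin{pmatrix}1&-M_{12}/M_{22}\\0&P_2/M_{22}\end{pmatrix}.$$
The same holds near $-q_*$ by symmetry. By (4.3), the matrices $L',R'$ and their inverses have $C^{10}$ norm at most $\delta^{-C}$. They equal the identity for $|q|\ge r_0/2$, so they define real invertible operators of type II. Their determinants have logarithms on the disc which are constant near its boundary. Hence $w(L')=w(R')=0$.

The operator $P'=L'N^\infty R'$ is scalar, and at $B'$ it vanishes exactly at $\pm(k_0+q_*)=\mp p$. By (4.3) and the last assertion of Lemma 4.2, it satisfies (b), (c) and the first bound in (a) with $A'=\delta^{-C_1}$. Here $C_1\ge6$ depends only on $\tau$.

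The ratio $P'(\cdot,B')/P(\cdot,B_*)$ is close to $1$ outside the inner discs. Its logarithm therefore continues into each disc punctured at the common zero, with gradient $O(1/\operatorname{dist}(k,\pm p))$. This gives (d).

*Size of the remainder.* Let $J$ be the first index with $\delta^{-C}\varepsilon_J^{1/2}\le(A')^{-C_0}$. Then $L'W^JR'$ satisfies the second bound in (a), and it remains to check (3.3).

For $|B-B'|\le1/A'$, (4.3) places $Z_j(B)$ within $A^C(\delta+\varepsilon_j^{\sigma/2})$ of $\pm k_0$. For non-resonant $n$ with $|n|\le H_j$, the distance from $\omega_n$ to $\{0,\pm\omega_{n_*}\}$ is at least
$$\gamma(H_j+A^2)^{-\tau}\ge A^{-C}\log^{-3\tau}(1/\varepsilon_j).\tag{4.4}$$
This is much larger than $A^C\varepsilon_j^{\sigma/2}$ for every $j$, by the choice of $C_0$. It is much larger than $A^C\delta$ for $j<J$, because then $\log(1/\varepsilon_j)=O(\log(1/\delta))$ and $\delta<A^{-D}$. So (3.3) holds, and $K$ is reduced at scale $A'$. No lower bound on $\delta$ has been used.

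### 4.5. Proof of Lemma 2.2

For a Diophantine slope the two steps can be repeated indefinitely. The scales tend to infinity, and the nested discs shrink to a field $B$.

At a resonant scale, (1.2) gives $\kappa(1+A^2)^{-\tau}<A^{-D}$. So only finitely many scales are resonant. At each later scale, $P$ changes by at most $A^{-C_0/2}$. The new left and right factors differ from $1$ by at most the same amount in $\|\cdot\|_{1/(2A)}$. Since $1+|n|\le2Ae^{|n|/(2A)}$, their products converge to invertible operators in the norm with weight $1+|n|$.

The remainders tend to zero, so $LKR=P$ in the limit. The limit $P$ vanishes at $\pm p$. In $C^1$ it differs by less than $1/(2A)$ from $P(\cdot,B_*)$ at the first scale $A$ after the last resonance. This gives the lower bound in (2.2) and the value of $w(P)$. ∎

## 5. Height correlations

### 5.1. The propagator

Let $\rho$ be Diophantine. Since $1/P$ is integrable, $K^{-1}=RP^{-1}L$ belongs to $L^1$, and $w(K)=(\rho_1,\rho_2)$. Put
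$$\alpha_j=\partial_jP(p),\qquad\zeta(x)=\alpha_1x_2-\alpha_2x_1,\qquad\varsigma=\operatorname{sign}\operatorname{Im}(\bar\alpha_1\alpha_2).$$
By (2.2), $\zeta$ is an isomorphism.

The inverse Fourier transform of $(\alpha_1k_1+\alpha_2k_2)^{-1}$ on $\mathbb R^2$ is $\varsigma/(2\pi\zeta(x))$. Near $p$, the difference between $1/P$ and the reciprocal of its linearization has derivatives of order $l\le4$ bounded by $C|k-p|^{-l}$. A dyadic decomposition therefore gives
$$P^{-1}(x,0)=\frac\varsigma\pi\operatorname{Re}\frac{e^{ip\cdot x}}{\zeta(x)}+O(|x|^{-2}).$$
The kernels of $L$ and $R$ are real and are $O((1+|x-y|)^{-10})$. Hence, uniformly in $\theta$,
$$K^{-1}(x,y)=\frac\varsigma\pi\operatorname{Re}\frac{F_xG_y}{\zeta(x-y)}+O(|x-y|^{-2}),\qquad F=Re^{ip\cdot x},\quad G=L^Te^{-ip\cdot x}.\tag{5.1}$$
Lemma 2.1 now proves part 1 of Theorem 1.1.

### 5.2. The Ward identity

By (2.2), $KF=0$ and $K^TG=0$. Since $K$ is real, the two flows
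$$I(\mathrm{wb})=G_{\mathrm w}K(\mathrm w,\mathrm b)F_{\mathrm b},\qquad \tilde I(\mathrm{wb})=G_{\mathrm w}K(\mathrm w,\mathrm b)\bar F_{\mathrm b}$$
are divergence free. Let $T,\tilde T$ be their primitives on the faces. They play the roles of the embedding and the origami map of [CLR].

On the edge of type $j$ at $x$, the flows have the form $I_j(\theta+\Omega x)$ and $e^{-2ip\cdot x}\tilde I_j(\theta+\Omega x)$. The Fourier coefficients of $I_j,\tilde I_j$ are summable against $1+|n|$.

Differentiate $LKR=P$ in $k_j$, apply the result to $e^{ip\cdot x}$, and take the spatial mean against $e^{-ip\cdot x}$. The terms containing $\partial_jL$ and $\partial_jR$ vanish, because $KF=0$ and $K^TG=0$. We obtain
$$i\int I_j\,d\theta=\alpha_j,\qquad j=1,2.\tag{5.2}$$
Thus the zero mode of $I$ has primitive $\pm i\zeta$, with a sign fixed by the orientation of the lattice.

Each Fourier mode of either flow is separately divergence free. A divergence-free flow of unit amplitude proportional to $e^{ik\cdot x}$, $k\ne0$, has a primitive bounded by $C/|k|$. By (1.1) and (1.2), each remaining mode contributes at most $C\min(|x-y|,(1+|n|)^\tau)$ times its amplitude to an increment of the primitive. Summing over $n$ gives
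$$T(x)-T(y)=\pm i\zeta(x-y)+O(|x-y|^{1-1/\tau}),\qquad\tilde T(x)-\tilde T(y)=O(|x-y|^{1-1/\tau}).\tag{5.3}$$

### 5.3. Convergence to the free field

In this subsection $\varepsilon$ is the lattice spacing. Take $2m$ points $z_i,z_i'$ in a bounded set, with $m\ge2$ and mutual distances at least $s$, where $\varepsilon\ll s\le1$. Join each $z_i'$ to $z_i$ by a path $\Gamma_i$ of bounded length, keeping different paths at distance at least $c_ms$.

The corresponding height increments are signed sums of centered edge indicators along these paths. By (2.1), the joint cumulant of $m$ distinct edges is
$$(-1)^{m-1}\sum_{\pi\ \mathrm{cyclic}}\prod_iK(\mathrm w_i,\mathrm b_i)K^{-1}(\mathrm b_i,\mathrm w_{\pi(i)}).$$
Insert (5.1) and write each real part as half the sum of two conjugate terms. Each edge then carries $I$, $\tilde I$, or one of their conjugates.

Sum by parts along the paths and use (5.3). The terms containing $\tilde I$ or its conjugate contribute $O(\varepsilon^{1/\tau}s^{-C_m})$, and so do all the remainders. In the surviving terms, either every edge carries $I$ or every edge carries $\bar I$. Up to the same error, the cumulant of the increments is
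$$2(-1)^{m-1}\operatorname{Re}\Big[\Big(\frac{\pm i}{2\pi}\Big)^m\int_{\zeta(\Gamma_1)}\!\!\cdots\int_{\zeta(\Gamma_m)}\sum_{\pi\ \mathrm{cyclic}}\prod_i\frac{d\zeta_i}{\zeta_i-\zeta_{\pi(i)}}\Big].$$
For $m\ge3$ the sum over cycles is zero. Indeed, as a function of $\zeta_1$ it vanishes at infinity, and the residues at its simple poles cancel in pairs. For $m=2$ the expression equals
$$-\frac1{2\pi^2}\operatorname{Re}\iint\frac{d\zeta_1\,d\zeta_2}{(\zeta_1-\zeta_2)^2},$$
which is the covariance of increments for the kernel in (1.3).

To control nearby points we prove that, for even $m$,
$$\mu_\theta\big((h(x)-h(y))^m\big)\le C_m\log^m(2+|x-y|).\tag{5.4}$$
Represent the $m$ factors along $m$ different circular arcs from $x$ to $y$, of length $O(|x-y|)$, which meet at fixed non-zero angles. An edge at distance $r$ from $\{x,y\}$ on one arc is at distance at least $cr-C$ from the other arcs. If $r$ exceeds a constant, centering removes the diagonal entry in its row of (2.1), and the other entries of that row are $O(1/r)$. The centered moment of $m$ such edges is therefore $O(\prod_i(1+r_i)^{-1})$. Summation gives (5.4).

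Since $\int u=0$, the variable $\int u(z)h(\lfloor z/\varepsilon\rfloor)dz$ is an integral of increments against the bounded density $u_+(z)u_-(z')/\int u_+$. In its $m$-th moment take $s=\varepsilon^{c}$, with $c=c(m)>0$ small. Configurations with two points closer than $s$ have volume $O(s^2)$. They are negligible by (5.4) and Hölder's inequality. On the other configurations the integrand differs from the Gaussian one by $o(1)$, uniformly. All moments thus converge to the Gaussian moments, which proves part 2. ∎

## 6. Resonant slopes

Fix $\rho$ with $2p=\omega_{n_*}$. Let $\mathcal G_\rho$ be the set of $\phi$, $\|\phi\|<\lambda_0$, for which there is a field $B$ such that $K^{-1}$ is bounded uniformly in $\theta$ and $w(K)=(\rho_1,\rho_2)$. This set is open, because $w$ is locally constant.

For $\phi\in\mathcal G_\rho$ the entries of $K^{-1}$ decay exponentially. Indeed, conjugation by $e^{v\cdot x}$ with small $v$ is a small perturbation of $K$. Lemma 2.1 then gives a unique state, with exponentially decaying correlations. Two arcs as in the proof of (5.4) give bounded height variance. There are countably many resonant slopes, so part 3 follows from the next lemma.

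**Lemma 6.1.** *The set $\mathcal G_\rho$ is dense in the ball $\|\phi\|<\lambda_0$.*

*Proof.* Run the induction of Section 4 until $A^2\ge|n_*|$. Every earlier resonance has $\delta>0$, because $n\mapsto\omega_n$ is injective. At this scale apply Lemma 3.1 as in Section 4.4, with $k_0=-p$. Choose the field at which $\beta=0$ in (4.2). Then (4.1) gives
$$X\le-\tfrac12|z|^2-|m_e|^2,\tag{6.1}$$
so $|\det M(q)|\ge A^{-C}|q|^2$. By (4.4), condition (3.3) holds for all $j$. Hence $LKR=N$ exactly, where $N$ is of type II and $L,R$ have exponentially decaying harmonics.

We first note that any invertible $N'$ of type II has $w(N')=(\rho_1,\rho_2)$ if $N'_0/P$ is close to $1$ outside the inner discs. Here $P=P(\cdot,B_*)$. To see this, let $M'$ be the block of $N'$. The ratio
$$\frac{\det M'(q)}{P(k_0+q)P(-k_0+q)}$$
has a logarithm in $W^{1,1}$ of the disc. On the boundary, this logarithm is the sum of the two values of $\log(N_0'/P)$. By Stokes' theorem, the inner and outer contributions to $w(N')-w(P)$ cancel.

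If $m(0)\ne0$, then $N$ is invertible by (6.1), and so $\phi\in\mathcal G_\rho$.

Otherwise $M(0)=0$. For a real trigonometric polynomial $\psi=(\psi_j)$, let $K_\psi$ be the derivative of $K$ with respect to $\phi$ in the direction $\psi$. Let $U(\psi)$ be the matrix (3.2), at $q=0$, of $LK_\psi R$. On the real vector space of these matrices, $\det$ is a real quadratic form. We use two facts about it.

First, the two columns of $R$ and the two rows of $L$ at the resonant momenta are Bloch waves. Writing out the matrix elements gives
$$U(\psi)=\sum_j\int\psi_j(\theta)U_j(\theta)\,d\theta,$$
where $U_j(\theta)$ is continuous and is the product of a column vector and a row vector. So the range of $U$ is spanned by matrices with zero determinant.

Second, differentiate $LKR=N$ in $k_1$ and use $M(0)=0$. This shows that $-i\partial_1M(0)$ lies in the range of $U$. Its determinant is non-zero by (6.1).

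A non-zero quadratic form on a space spanned by null vectors takes both signs. We may therefore choose $\psi$ with $\det U(\psi)<0$.

Replace $\phi$ by $\phi+t\psi$, keep $B,L,R$ fixed, and let $t\downarrow0$. Apply the single step (3.4) to the resulting perturbation of $N$, with $\varepsilon$ a constant multiple of $t$. The cutoff $\chi$ is supported in $|q|=O(t^{\sigma/2})$. So every surviving non-resonant harmonic has $|n|\ge t^{-c}$, and we obtain $N'+o(t)$ with $N'$ of type II.

Where $\chi=1$, the block of $N'$ is
$$M'(q)=q\cdot\partial M(0)+tU(\psi)+O(|q|^2+t^2).$$
The real part of its determinant is even in $q$, and hence is at most $-c(|q|^2+t^2)$. Where $\chi\ne1$ we have $|q|\ge ct^{\sigma/2}$, and the perturbation of size $O(t)$ is negligible. Thus $(N')^{-1}$ has operator norm $O(1/t)$. The term $o(t)$ affects neither invertibility nor $w$. So $\phi+t\psi\in\mathcal G_\rho$ for all small $t>0$. ∎

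## Appendix A. Proof of Lemma 2.1

Let $\mathfrak n$ be the distribution of $|K|$ under the trace. By hypothesis $\int s^{-1}d\mathfrak n(s)<\infty$. Put $\mathcal F=\int\log s\,d\mathfrak n(s)$.

Let $\Lambda=\Lambda_l$ consist of the vertices with $|x|_\infty\le l$, and let $|\Lambda|=(2l+1)^2$. For a matching $\xi$, let $K_\xi$ be the restriction of $K$ to the vertices of $\Lambda$ that $\xi$ matches inside $\Lambda$. By Kasteleyn's theorem, the partition function with boundary condition $\xi$ is $Z_\Lambda(\xi)=|\det K_\xi|$.

The matrix $K_\xi$ is obtained from the restriction $K_\Lambda$ by deleting $O(l)$ rows and columns. Comparing moments and using unique ergodicity, we see that its singular value distribution tends to $\mathfrak n$, uniformly in $\theta$ and $\xi$. Call a state *maximal* if
$$\liminf_{l\to\infty}|\Lambda|^{-1}\mathbb E\log Z_\Lambda(\xi)\ge\mathcal F ,$$
where $\mathbb E$ includes the average over $\theta$.

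**Step 1: a maximal state exists.** Let $Z^\epsilon_\Lambda$ be the partition function of partial matchings of $\Lambda$, with weight $\epsilon<1$ for each unmatched white vertex. Expand the determinant in minors, and bound each minor by its permanent. This gives
$$\det(K_\Lambda^*K_\Lambda+\epsilon^2)\le(Z_\Lambda^\epsilon)^2 .$$
Hence $|\Lambda|^{-1}\log Z_\Lambda^\epsilon\ge\mathcal F-o(1)$ if $\epsilon=\epsilon_l\to0$ slowly enough. The mean density of unmatched vertices is then $O(1/\log(1/\epsilon))$.

Average these measures over $\theta$ and over translations, and take a weak limit. The limit is a state. Fix a box $\Lambda_r$ and consider the edges at its white vertices. By subadditivity, concavity and upper semicontinuity of entropy, their entropy given $\theta$ plus their mean log-weight is at least $|\Lambda_r|\mathcal F$. By the Gibbs property, the same sum is at most $\mathbb E\log Z_{\Lambda_r}(\xi)+O(r)$. So the state is maximal.

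**Step 2: every maximal state $\nu$ satisfies (2.1).** Fix distinct edges $\mathrm e_1,\dots,\mathrm e_m$ and small real numbers $t_i$. Let $S$ be the matrix with entries $t_iK(\mathrm e_i)$ on these edges and zero elsewhere. Put
$$f=\prod_i(1+t_i\mathbf 1_{\mathrm e_i\in\xi}),\qquad\mathfrak d=\det(1+K^{-1}S).$$
Let $g_r$ be the conditional expectation of $f$ given $\theta$ and the edges not contained in $\Lambda_r$. By backward martingale convergence, $g_r\to g=\nu(f\mid\mathcal T)$, where $\mathcal T$ is the tail field, including $\theta$. We claim that $g\le\mathfrak d$ almost surely.

A subscript $x$ will denote translation by $x$. Take a uniformly shifted copy of $(2r+3)\mathbb Z^2$, and let $\mathcal X$ be the set of its points $x$ with $x+\Lambda_{r+1}\subset\Lambda$. Let $\mathbb E'$ denote expectation conditioned on the shift, on $\theta$, and on the edges not contained in $\Lambda$. Define
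$$\mathcal X'=\{x\in\mathcal X:\mathbb E'\log g_{r,x}>\log\mathfrak d_x\},\qquad S'=\sum_{x\in\mathcal X'}S_x .$$
The boxes $x+\Lambda_r$ are independent given their exterior. By Jensen's inequality,
$$\log\frac{|\det(K_\xi+S')|}{Z_\Lambda(\xi)}=\log\mathbb E'\prod_{x\in\mathcal X'}g_{r,x}\ \ge\sum_{x\in\mathcal X'}\mathbb E'\log g_{r,x}.\tag{A.1}$$

We now bound the determinant from above. Let $K_\epsilon$ be obtained from $K_\xi$ by raising to $\epsilon$ all singular values below $\epsilon$. Let $\Pi_x$ project on the black ends of the edges translated by $x$, and let $\Pi=\sum_{x\in\mathcal X'}\Pi_x$. Put
$$E=\Pi K_\epsilon^{-1}S'-\sum_{x\in\mathcal X'}\Pi_xK^{-1}S_x,\qquad \mathcal M=1+K_\epsilon^{-1}S'-E .$$
The matrix $\mathcal M$ is block triangular with respect to $\Pi$. Since the $t_i$ are small,
$$\det\mathcal M=\prod_{x\in\mathcal X'}\mathfrak d_x,\qquad\|\Pi\mathcal M^{-1}\|\le2,\qquad\|\mathcal M^{-1}\|\le C/\epsilon .$$
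We have $K_\epsilon^{-1}(K_\xi+S')=\mathcal M+E+(K_\epsilon^{-1}K_\xi-1)$ and $E=E\Pi$. The inequality $|\det(1+X)|\le e^{\|X\|_1}$, with $\|\cdot\|_1$ the trace norm, therefore gives
$$\log|\det(K_\xi+S')|\le\log|\det K_\epsilon|+\sum_{x\in\mathcal X'}\log\mathfrak d_x+2\|E\|_1+\frac C\epsilon\big(\mathfrak n[0,\epsilon]+o(1)\big)|\Lambda|.\tag{A.2}$$

To estimate $E$, fix $\eta>0$ and a polynomial $\mathfrak p$ with $\int|s\,\mathfrak p(s^2)-s^{-1}|\,d\mathfrak n\le\eta$. For small $\epsilon$ and large $l$, the matrix
$$X=K_\epsilon^{-1}-\mathfrak p(K_\xi^*K_\xi)K_\xi^*$$
has trace norm at most $3\eta|\Lambda|$. For any projections $\Pi_1,\Pi_2$,
$$\|\Pi_1X\Pi_2\|_1\le\tfrac12\big(\operatorname{Tr}\Pi_1|X^*|+\operatorname{Tr}\Pi_2|X|\big).$$
Enlarging $\mathcal X'$ to $\mathcal X$ and averaging over the shift gives $\mathbb E\|\Pi XS'\|_1\le C\eta|\Lambda|/r^2$.

The polynomial term has finite range. For large $r$ it does not couple different points of $\mathcal X$. Near each of them its entries are those of $\mathfrak p(K^*K)K^*$, which are within $\eta$ of those of $K^{-1}$ in $L^1(d\theta)$. Thus $\mathbb E\|E\|_1\le C\eta|\Lambda|/r^2$.

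Combine (A.1) and (A.2), take expectations, and use maximality. Let $l\to\infty$ and then $\epsilon\to0$. In these limits $|\Lambda|^{-1}\log|\det K_\epsilon|\to\mathcal F$ and $\mathfrak n[0,\epsilon]/\epsilon\to0$. By Jensen's inequality and translation invariance we obtain
$$\mathbb E\big(\mathbb E[\log g_r\mid\mathcal T]-\log\mathfrak d\big)_+\le C\eta .$$
Letting $r\to\infty$ and then $\eta\to0$ proves the claim.

Both $g$ and $\mathfrak d$ are affine in each $t_i$ and equal $1$ at $t=0$. The average of $\mathfrak d-g\ge0$ over all sign changes of the $t_i$ is therefore zero. So $g=\mathfrak d$, and comparing coefficients gives (2.1). By continuity, (2.1) defines a Gibbs measure $\mu_\theta$ for every $\theta$.

The mean edge densities are $\langle K^{(j)}K^{-1}\rangle=\rho_j$. The edge covariances tend to zero at large distance, so $\mu$ has slope $\rho$.

**Step 3: every state $\nu'$ of slope $\rho$ is maximal.** Sample $\xi$ from $\mu_\theta$ and $\xi'$ from $\nu'_\theta$. By the ergodic theorem, with probability tending to one, both uncentered height functions are within $o(l)$ of the same linear function on $\Lambda_{2l}$.

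Fix $\eta>0$. Since all $\rho_j$ are positive, this linear function satisfies the Lipschitz constraints on height functions strictly. The heights of $\xi$ near $\Lambda_l$ and those of $\xi'$ outside $\Lambda_{(1+\eta)l}$ are therefore compatible, and extend to the height function of one matching [CKP]. It follows that
$$Z_{\Lambda_{(1+\eta)l}}(\xi')\ge e^{-C\eta l^2}Z_{\Lambda_l}(\xi).$$
Since $|\log Z_\Lambda|\le C|\Lambda|$ always, the exceptional event is negligible. Hence $\nu'$ is maximal, and Step 2 gives $\nu'=\mu$. ∎

## Appendix B. The initial scale for nearly frozen slopes

Let $t=\pi\rho_2\le t_0$, where $t_0$ is a small constant. Put $t'=\pi\rho_1\in[t,\pi/2]$, $b=e^{B_1^0}$ and $a=e^{B_2^0}$. Then $1/2\le b\le1$, $a\le1$, and
$$b\sin t=a\sin t',\qquad b\cos t+a\cos t'=1 .$$
In particular $at'\asymp t$. We show that $K$ is reduced at scale $A=t^{-3}$.

By (1.1) we can solve
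$$u(\theta+\Omega e_1)-u(\theta)=\phi_0-\phi_1-\int(\phi_0-\phi_1)\,d\theta .$$
Multiply $K$ on the left by $e^{-\phi_0-u}$ and on the right by $e^u$, and shift $B_1$ by a constant. This makes the weights of types $0$ and $1$ constant. The operator becomes $P^0+V$, with $\|V\|_{s_0/2}\le Ca\|\phi\|$ on $|B-B^0|\le1$.

Apply Lemma 3.1 in type I with a fixed small $\varepsilon$. For $\lambda_0$ small, independently of $\rho$, we obtain
$$P:=N^\infty=P^0+af,\qquad\|f\|_{C^{10}}\le\eta,$$
where $\eta$ is as small as we wish.

Write $k=(\pi,\pi)+q$ with $q\in[-\pi,\pi]^2$. Then $p$ corresponds to $q_*=(-t,t')$, and
$$P^0(\cdot,B^0)=1-be^{iq_1}-ae^{iq_2}=:\mathcal P(q).$$
Consider the map $B\mapsto(\operatorname{Re}P(p,B),\ t^{-1}\operatorname{Im}P(p,B))$. For $f=0$ it has bounded derivatives, and its Jacobian at $B^0$ is $b\sin t/t\asymp1$. Since $\operatorname{Im}f$ is odd in $q$ and $at'\asymp t$, the contribution of $f$ is $O(\eta)$ in $C^1$. Hence there is $B_*=B^0+O(\eta)$ with $P(p,B_*)=0$, and (c) holds. The real part of this equation gives $B_{*,1}-B^0_1=O(\eta a)$. Consequently
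$$P(\cdot,B_*)=\mathcal P+av,\qquad\|v\|_{C^2}\le C\eta,\qquad v(\pm q_*)=0 .$$

Comparing the moduli of the terms of $\mathcal P$, and taking its imaginary part, gives
$$a|q_2^2-t'^2|+|q_1^2-t^2|+\Big|\sin q_1+\frac{\sin t}{\sin t'}\sin q_2\Big|\le C|\mathcal P(q)|.\tag{B.1}$$
The function $q_1-(t/\sin t)\sin q_1$ vanishes at $\pm t$, so it is $O(|q_1^2-t^2|)$. By (B.1), $q$ therefore lies within horizontal distance $C|\mathcal P(q)|$ of the curve
$$q_1=-t\,\frac{\sin q_2}{\sin t'} .$$
This curve has bounded derivatives and passes through $\pm q_*$. Along it, $|v|\le C\eta|q_2^2-t'^2|$. Using (B.1) again, we conclude that
$$a|v|\le C\eta|\mathcal P|\le\tfrac12|\mathcal P|,\qquad|\mathcal P(q)|\ge ct\operatorname{dist}(q,\pm q_*).$$
These two bounds give (b) and (d).

For $|B-B_*|\le t^3$, (B.1) confines $Z_j(B)$ to the strip $|q_1|\le C(t+\varepsilon_j^{\sigma/2})$. By (1.1) with $e=e_1$, condition (3.3) holds as long as
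$$2C(t+\varepsilon_j^{\sigma/2})<\gamma H_j^{-\tau}.$$
Let $J$ be the first index with $\varepsilon_J^{1/2}\le A^{-C_0}$. For $j<J$ we have $H_j=O(\log^3(1/t))$. The inequality therefore holds for all such $j$ if $\varepsilon$ and $t_0$ are small enough. This gives (a). Finally $|2p|\ge2t\ge1/A$, and $A\ge A_0$ for small $t_0$. ∎

## References

[BCT] C. Boutillier, D. Cimasoni, B. de Tilière, *Minimal bipartite dimers and higher genus Harnack curves*, Probab. Math. Phys. 4 (2023).

[BLR] N. Berestycki, B. Laslier, G. Ray, *Dimers and imaginary geometry*, Ann. Probab. 48 (2020).

[CKP] H. Cohn, R. Kenyon, J. Propp, *A variational principle for domino tilings*, J. Amer. Math. Soc. 14 (2001).

[CLR] D. Chelkak, B. Laslier, M. Russkikh, *Dimer model and holomorphic functions on t-embeddings of planar graphs*, Proc. London Math. Soc. 126 (2023).

[CO] J. Cardy, S. Ostlund, *Random symmetry-breaking fields and the XY model*, Phys. Rev. B 25 (1982).

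[DKLM] H. Duminil-Copin, K. K. Kozlowski, P. Lammers, I. Manolescu, *Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$*, arXiv:2603.06268.

[dT] B. de Tilière, *Scaling limit of isoradial dimer models and the case of triangular quadri-tilings*, Ann. Inst. H. Poincaré Probab. Statist. 43 (2007).

[E] L. H. Eliasson, *Floquet solutions for the 1-dimensional quasi-periodic Schrödinger equation*, Commun. Math. Phys. 146 (1992).

[GM] M. Gallone, V. Mastropietro, *Universality in the 2d quasi-periodic Ising model and Harris–Luck irrelevance*, Commun. Math. Phys. 405 (2024).

[GMRT] A. Giuliani, V. Mastropietro, B. Renzi, F. Toninelli, *Rough-to-frozen transition in non-integrable dimer models*, arXiv:2611.05516.

[GMT] A. Giuliani, V. Mastropietro, F. Toninelli, *Height fluctuations in interacting dimers*, Ann. Inst. H. Poincaré Probab. Statist. 53 (2017).

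[K1] R. Kenyon, *Dominos and the Gaussian free field*, Ann. Probab. 29 (2001).

[K2] R. Kenyon, *Height fluctuations in the honeycomb dimer model*, Commun. Math. Phys. 281 (2008).

[KOS] R. Kenyon, A. Okounkov, S. Sheffield, *Dimers and amoebae*, Ann. of Math. 163 (2006).

[M] V. Mastropietro, *Stability of Weyl semimetals with quasiperiodic disorder*, Phys. Rev. B 102 (2020).

[MP] J. Moser, J. Pöschel, *An extension of a result by Dinaburg and Sinai on quasi-periodic potentials*, Comment. Math. Helv. 59 (1984).

[MT] Q. Moulard, F. Toninelli, *Dimers with layered disorder*, preprint (2025).

[S] S. Sheffield, *Random surfaces*, Astérisque 304 (2005).

[TD] J. Toner, D. P. DiVincenzo, *Super-roughening: a new phase transition on the surfaces of crystals with quenched bulk disorder*, Phys. Rev. B 41 (1990).
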